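\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\del}{\partial}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{definition}
\newtheorem{de}{Definition}[section]
\theoremstyle{plain}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{theorem}[de]{Theorem}
\numberwithin{equation}{section}

\title[Non-convergent solutions of a homogeneous heat equation]{Non-Convergent Solutions of $u_t=\Delta u+f(u)$ on Perforated and Graph-like Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct bounded solutions of the spatially homogeneous equation $u_t=\Delta u+f(u)$, on smooth bounded domains in every dimension $N\geq2$, which do not converge as $t\to\infty$. Their $\omega$-limit sets are closed curves of equilibria. The function $f$ can be taken in any Gevrey class of order $s>1$, whereas for analytic $f$ convergence holds by a theorem of Simon. The earlier counterexamples needed a nonlinearity depending on $x$.

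For Dirichlet conditions any smooth domain will do, once finitely many small balls have been removed: the strange term generated by the holes takes over the role of the $x$-dependence. For Neumann conditions we use a graph-like domain with three large vertices.
\end{abstract}
\maketitle

\section{Introduction}
Let $N\geq 2$, let $D\subset\R^N$ be a smooth bounded domain and let $f\in C^\infty(\R)$. The equation $u_t=\Delta u+f(u)$, with Dirichlet or Neumann boundary conditions, is a gradient flow. Every bounded solution therefore approaches the set of equilibria as $t\to\infty$. Must it converge to a single equilibrium?

This question has a long history (cf. the surveys \cite{Pol02,HJ}). The answer is positive in one space dimension \cite{Zel,Mat}, and in all dimensions if $f$ is real analytic \cite{Sim}. It is also positive if the linearisations at the equilibria have at most one-dimensional kernels \cite{HR}, and for positive solutions of the Dirichlet problem on a ball \cite{HP}. In finite dimensions, on the other hand, a smooth gradient flow can spiral towards a circle of critical points \cite{PdM}. Pol\'a\v cik and Rybakowski \cite{PR96} reproduced this behaviour in an equation $u_t=\Delta u+f(x,u)$ on a disc, and Pol\'a\v cik and Simondon \cite{PS} did so with $f\in C^\infty$ on arbitrary domains. The dependence on $x$ is essential in both constructions, and to our knowledge the homogeneous case $f=f(u)$ has remained open. For homogeneous equations, non-convergence is known when the domain is $\R^N$ \cite{PY}, and when $f$ depends on $\nabla u$, so that the gradient structure is lost \cite{DP}.

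We show that the answer in the homogeneous case is negative. Our starting point is the article \cite{Ros} by R\"osler, in which small Dirichlet holes serve to change the spectrum of a graph-like domain in a controlled way. Holes of the critical size act as a potential, the \emph{strange term} of \cite{MK,CM}, and they do so in the norm-resolvent sense \cite{CDR,KP,Ros}. One can therefore design eigenfunctions with the help of a potential, and afterwards exchange the potential for holes.

This alone does not remove the $x$-dependence from \cite{PR96,PS}, for two reasons. First, holes reproduce a potential only approximately, and an arbitrarily small perturbation can restore convergence. Second, those works choose $f(x,u)$ so as to control the flow on a two-dimensional centre manifold, and a function of one variable gives far less freedom. We use a different mechanism, which is stable under approximation of the eigenfunctions. Let $\lambda$ be a double eigenvalue and let $f(u)=\lambda u$ on an interval around $0$. The eigenfunctions with values in this interval form a convex set of equilibria. A change of $f$ near an end of the interval is felt only at the peak of an eigenfunction. We show that a suitable change moves the solution along the boundary of the convex set, in the direction in which the peak becomes sharper. If maxima and minima take turns, the solution can be driven round forever. We call an eigenspace that allows this a \emph{ratchet}.

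Several other ingredients are borrowed. The use of flat nonlinearities on a two-dimensional centre manifold goes back to \cite{PR96,PS}, and the idea of choosing the domain to make up for the homogeneity of the equation to \cite{DP}. We localise by a large potential as in \cite{PR98}, and we preserve a multiple eigenvalue by the transversality argument of \cite{CdV}.

The plan of the article is the following. Section \ref{sec:setting} describes the perforation and defines ratchets, and Section \ref{sec:main} states the results. In Sections \ref{sec:general} and \ref{sec:proof} we show that every ratchet gives rise to a non-convergent solution. Section \ref{sec:norm} contains the homogenisation result that we need. Ratchets are then constructed on perforated domains in Section \ref{sec:perforated} and on graph-like domains in Section \ref{sec:graph}.

\section{Geometric setting}\label{sec:setting}
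Throughout, $N\geq2$ and a \emph{domain} is a bounded, connected, open subset of $\R^N$. On a smooth domain $D$ we study real classical solutions of
\begin{equation}\label{pde}
\begin{cases}
u_t=\Delta u+f(u)&\text{in }D\times(0,\infty),\\
u=0\quad\text{or}\quad\del_\nu u=0&\text{on }\del D\times(0,\infty).
\end{cases}
\end{equation}
The set of accumulation points of $u(\cdot,t)$ in $C(\overline D)$ as $t\to\infty$ is denoted by $\omega(u)$. For $s>1$ we use the Gevrey norm $\|g\|_s:=\sup_{j\geq0}(j!)^{-s}\|g^{(j)}\|_{L^\infty(\R)}$.

Let $\Om$ be a smooth domain and let $0\leq\mu\in L^\infty(\Om)$. For $i\in2\eps\mathbb Z^N$ let $Q_i$ be the closed cube with centre $i$ and side $2\eps$. Let $L_\eps$ be the set of those $i$ for which $Q_i\subset\Om$ and $\int_{Q_i}\mu>0$. For $i\in L_\eps$ define $r_i\in(0,\eps)$ by
\begin{equation}\label{radii}
\operatorname{cap}\bigl(\overline{B_{r_i}(i)},B_\eps(i)\bigr)=\int_{Q_i}\mu\,dx,
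\end{equation}
where $\operatorname{cap}(K,B)=\inf\{\int|\nabla v|^2:v\in H^1_0(B),\ v=1\text{ on }K\}$. The perforated domain is
\[
\Om_\eps(\mu):=\Om\setminus\bigcup_{i\in L_\eps}\overline{B_{r_i}(i)}.
\]
The radii are $O(\eps^{N/(N-2)})$ if $N\geq3$ and exponentially small if $N=2$. Hence the total volume and the total surface area of the holes tend to $0$ with $\eps$.

Next we describe the eigenspaces we are looking for. Let $Z\subset\R^N$ be compact and let $E\subset C(Z)$ be a two-dimensional real vector space. For $p\in E$ put $c(p):=\max_Zp$. We call $p$ \emph{regular} if $c(p)$ is positive and is attained at a single point $x_p$, this point is interior to $Z$, all elements of $E$ are smooth near it, and
\[
h(p):=\det\bigl(-\nabla^2p(x_p)\bigr)>0.
\]
The regular elements form an open cone. On it $x_p$, $c$ and $h$ depend smoothly on $p$, and
\begin{equation}\label{dc}
dc_p(v)=v(x_p)\qquad(v\in E).
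\end{equation}

\begin{de}
Let $\mathcal C:=\{p\in E\setminus\{0\}:c(p)\geq c(-p)\}$. We call $E$ a \emph{ratchet} if
\begin{enumerate}
\item[(R1)] every $p\in\mathcal C$ is regular;
\item[(R2)] $dc_p$ and $dc_{-p}$ are linearly independent whenever $p,-p\in\mathcal C$;
\item[(R3)] for one of the two orientations of $E$, one has $dc\wedge dh>0$ on all of $\mathcal C$.
\end{enumerate}
\end{de}

\section{Main results}\label{sec:main}
Our first result concerns Dirichlet conditions.

\begin{theorem}\label{th:dirichlet}
Let $\Om\subset\R^N$, $N\geq2$, be any smooth domain, and let $s>1$ and $\eta>0$. There exist a finite union $T\subset\Om$ of disjoint closed balls, of total volume and surface area less than $\eta$, and a function $f\in C^\infty(\R)$ of Gevrey class $s$, with the following property. The Dirichlet problem \eqref{pde} on $D=\Om\setminus T$ has a bounded solution $u$ for which $\omega(u)$ is homeomorphic to a circle.
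\end{theorem}

The dynamical part of the proof works for either boundary condition.

\begin{theorem}\label{th:ratchet}
Let $D$ be a smooth domain, and let $\lambda$ be a Dirichlet or Neumann eigenvalue of $-\Delta$ whose eigenspace $E\subset C(\overline D)$ is a ratchet. Let $s>1$ and $\eta>0$. Then there exist $\ell_\pm>0$ and $g\in C_c^\infty(\R)$, with $\|g\|_s<\eta$ and $g=0$ on $[-\ell_-,\ell_+]$, such that problem \eqref{pde} with $f(u)=\lambda u-g(u)$ has a bounded solution whose $\omega$-limit set is the boundary in $E$ of the convex body
\[
K_\ell:=\{p\in E:-\ell_-\leq p\leq\ell_+\text{ in }D\}.
\]
\end{theorem}

\subsection*{Graph-like domains}
For Neumann conditions we obtain a ratchet by joining three nearly spherical bodies in a cycle by thin tubes.

\begin{theorem}\label{th:neumann}
For every $N\geq2$ and $s>1$ there exist a smooth domain $D\subset\R^N$ and a function $f\in C^\infty(\R)$ of Gevrey class $s$ such that the Neumann problem \eqref{pde} has a bounded positive solution $u$ for which $\omega(u)$ is homeomorphic to a circle.
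\end{theorem}

\section{General results on ratchets}\label{sec:general}
We begin with the stability of ratchets under approximation. Hypothesis (b) below is one-sided, because eigenfunctions on perforated domains do not converge uniformly.

\begin{lemma}\label{lem:open}
Let $E\subset C(Z)$ satisfy \emph{(R1)} and \emph{(R2)}, and let $O\subset Z$ be an open set containing $x_p$ for all $p\in\mathcal C$. Let $Z_j$ be uniformly bounded compact sets and let $\iota_j:E\to E_j\subset C(Z_j)$ be linear isomorphisms. Assume that for each $p\in E$:
\begin{enumerate}[(a)]
\item every compact subset of $O$ lies in $Z_j$ for large $j$, and $\iota_jp\to p$ in $C^\infty_{\rm loc}(O)$;
\item if $x_j\in Z_j$ and $x_j\to x$ along a subsequence, then $x\in Z$ and, along that subsequence, $\limsup(\iota_jp)(x_j)\leq\max\{p(x),0\}$.
\end{enumerate}
Then $E_j$ satisfies \emph{(R1)} and \emph{(R2)} for large $j$, and its cone $\mathcal C_j$ is mapped by $\iota_j^{-1}$ into any given conic neighbourhood of $\mathcal C$. If $E$ is a ratchet, so is $E_j$ for large $j$.
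\end{lemma}
\begin{proof}
By (b), applied to $\pm p$, the maps $\iota_j$ are uniformly bounded. Suppose that $\iota_jp_j\in\mathcal C_j$ and $p_j\to p\neq0$ along a subsequence. One of $\pm p$ lies in $\mathcal C$, so (a) gives
\[
\liminf c(\iota_jp_j)=\liminf\|\iota_jp_j\|_\infty\geq\|p\|_\infty .
\]
By (b), every accumulation point $x$ of maximum points of $\iota_jp_j$ satisfies $p(x)\geq\|p\|_\infty$. Thus $p\in\mathcal C$ and $x=x_p$. By smooth convergence near $x_p$, the element $\iota_jp_j$ is regular for large $j$, and the differentials of $c\circ\iota_j$ and $h\circ\iota_j$ at $p_j$ converge to $dc_p$ and $dh_p$. If also $-\iota_jp_j\in\mathcal C_j$, the same applies to $-p_j$. All assertions now follow by contradiction.
\end{proof}

From now until the end of Section \ref{sec:proof}, let $D,\lambda,E$ be as in Theorem \ref{th:ratchet}. We give $E$ the $L^2$ inner product, written with a dot, and the orientation from (R3). Let $P$ be the orthogonal projection onto $E$, and put $n:=\nabla c$. The next statement is a standard centre manifold reduction (cf. \cite{Hen}). We include the proof because we need the dependence on $g$.

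\begin{prop}\label{prop:cm}
There are $\eps_0,C>0$ such that to every $g\in C_c^\infty(\R)$ with $g(0)=0$ and $\|g'\|_\infty<\eps_0$ there belongs a map $\sigma_g:E\to C(\overline D)$ with the following properties.
\begin{enumerate}[(i)]
\item $\|\sigma_g(p)-\sigma_{\tilde g}(\tilde p)\|_\infty\leq C(|p-\tilde p|+\|g-\tilde g\|_\infty)$.
\item If $p(t)$ solves
\begin{equation}\label{ode}
\dot p=-Pg\bigl(p+\sigma_g(p)\bigr),
\end{equation}
then $u=p+\sigma_g(p)$ solves \eqref{pde} with $f(u)=\lambda u-g(u)$.
\item If $g(p)\equiv0$ or $g(p+\sigma_g(p))\equiv0$ in $D$, then $\sigma_g(p)=0$ and $p$ is a rest point of \eqref{ode}.
\end{enumerate}
\end{prop}
\begin{proof}
Let $X=C_0(D)$ in the Dirichlet case and $X=C(\overline D)$ in the Neumann case. Let $P_>$ and $P_<$ be the spectral projections of $-\Delta$ above and below $\lambda$. Put $G(t)=e^{t(\Delta+\lambda)}P_>$ for $t>0$ and $G(t)=-e^{t(\Delta+\lambda)}P_<$ for $t<0$. The heat semigroup is bounded on $X$ and maps $L^2$ to $X$, so $\|G(t)\|_{\mathcal L(X)}\leq Ce^{-2\alpha|t|}$ for some $\alpha>0$. For small $\eps_0$, the right-hand side of
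\[
u(t)=p-\int_0^tPg(u(t'))\,dt'-\int_\R G(t-t')g(u(t'))\,dt'
\]
is a uniform contraction in the norm $\sup_{t\in\R}e^{-\alpha|t|}\|u(t)\|_X$. Its fixed point is a mild, hence classical, solution of the equation. Define $\sigma_g(p):=u(0)-p$.

Property (i) is the Lipschitz dependence of the fixed point on the data. Uniqueness and translation in time give $u(t)=Pu(t)+\sigma_g(Pu(t))$, which implies (ii). If $g(p)\equiv0$, the fixed point is $u\equiv p$. If $g(p+\sigma_g(p))\equiv0$, then $p$ is a rest point, so $u$ is constant in time and both integrals vanish. This proves (iii).
\end{proof}

\begin{lemma}\label{lem:cone}
Let $q$ be regular, and let $\varphi\geq0$ be continuous and supported in $\{q\geq c(q)-r\}$. Then $P\varphi=\|\varphi\|_{L^1}(n(q)+o(1))$ as $r\to0$, uniformly in $\varphi$ and locally uniformly in $q$.
\end{lemma}
\begin{proof}
For $v\in E$ we have $v\cdot P\varphi=\int v\varphi$. The support of $\varphi$ shrinks to $x_q$, and $v(x_q)=v\cdot n(q)$ by \eqref{dc}.
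\end{proof}

\section{Proof of Theorem \ref{th:ratchet}}\label{sec:proof}
\subsection{Auxiliary results}
By the Morse lemma with parameters, for regular $p$ and small $r\geq0$,
\begin{equation}\label{volume}
|\{p>c(p)-r\}|=r^{N/2}a(p,r),\qquad a(p,r)=a_0(p)+a_1(p)r+O(r^2),
\end{equation}
where $a_0=2^{N/2}|B_1|h^{-1/2}$. Indeed, $a(p,r)=\int_{B_1}\mathcal J(p,\sqrt r\,y)\,dy$, where $\mathcal J$ is the Jacobian of the Morse chart. This is a smooth even function of $\sqrt r$, so $a$ is smooth in $(p,r)$ up to $r=0$.

Let $\tau(p)$ be the component of $-\nabla a_0(p)$ orthogonal to $n(p)$. By (R3), near $\mathcal C$ it is a non-zero tangent vector to the level curve of $c$, and it points anticlockwise.

A nonlinearity of one sign that acts only near the peak moves $p$ in the direction $-n$, by Lemma \ref{lem:cone}. The key observation is that a nonlinearity which changes sign can move $p$ almost tangentially.

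\begin{lemma}\label{lem:model}
Fix $\Lambda>0$ and let $q$ range over a compact set of regular elements. For all small $\delta>0$ there is a function $\gamma$ with $\|\gamma\|_s<\infty$, supported in $[c(q)-\delta,c(q)+2\delta]$ and positive on $(c(q)-\delta,c(q)-\frac34\delta]$, with the following property. The solution of
\begin{equation}\label{model}
\dot m=-P\gamma(m),\qquad m(0)=q,
\end{equation}
converges as $t\to\infty$, and $z:=1+(c(m)-c(q))/\delta$ decreases from $1$ to $0$ with $\dot z<0$. As $\delta\to0$,
\begin{equation}\label{path}
m=q+\delta\Bigl(\Lambda\min\{1-z,\tfrac12\}\,\tau(q)-(1-z)\frac{n(q)}{|n(q)|^2}\Bigr)+o(\delta),
\end{equation}
uniformly in $q$ and $z\in(0,1]$. On $[\frac12,1]$ this expansion may be differentiated with respect to $z$.
\end{lemma}
\begin{proof}
On smooth functions vanishing for $z\leq0$, consider
\[
I\Gamma(z):=\int_0^z\Gamma(z-r)r^{N/2}\,dr .
\]
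Since $I^2$ is a constant multiple of $(N+2)$-fold integration, $I$ is invertible and $I^{-1}$ is a multiple of $\del_z^{N+2}I$. Both $I$ and $I^{-1}$ preserve Gevrey classes, and the values of the image on $(-\infty,z]$ depend only on the values of the argument there.

Fix $s'\in(1,s)$. We choose functions $\Gamma_*,F_0,F_1$ of Gevrey class $s'$, vanishing for $z\leq0$, such that
\begin{itemize}
\item $\Gamma_*>0$ on $(0,\infty)$;
\item $F_0=I\Gamma_*$ on $[0,\frac14]$, $F_0'>0$ on $(0,\frac12)$, and $F_0=1$ on $[\frac12,\infty)$;
\item $F_1=0$ on $[0,\frac14]$ and $F_1'=1$ on $[\frac13,\infty)$.
\end{itemize}
To obtain $F_0'$, multiply the positive function $(I\Gamma_*)'$ by a cutoff and normalise $\Gamma_*$. By the definition of $\tau$, there is $b=b(q)\in\R$ such that, at $q$,
\[
ba_0n+\nabla a_0+(\tfrac N2+1)a_1n=w:=\frac{n}{\Lambda|n|^2}-\tau .
\]
Note that $w\cdot n(q)=1/\Lambda>0$. Let $\Gamma$ be the product of $I^{-1}(F_0+\delta bF_1)$ with a cutoff of class $s'$ which equals $1$ for $z\leq2$ and $0$ for $z\geq3$. Put
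\[
\gamma(y):=\Gamma\bigl(1+(y-c(q))/\delta\bigr).
\]
Then $\|\gamma\|_s<\infty$ because $s'<s$, and $\gamma$ has the stated sign because $\Gamma=\Gamma_*$ on $[0,\frac14]$.

Consider $p$ with $|p-q|\leq\sqrt\delta$ and $z=1+(c(p)-c(q))/\delta\in(0,1]$. The field $X(p):=P\gamma(p)$ is the gradient of
\[
\int_D\int_0^{p(x)}\gamma(y)\,dy\,dx=\int_0^\infty\gamma(y)\,|\{p>y\}|\,dy
=\delta^{\frac N2+1}\int_0^z\Gamma(z-r)r^{N/2}a(p,\delta r)\,dr .
\]
We differentiate, insert \eqref{volume}, and use $\int_0^z\Gamma'(z-r)r^{N/2+1}dr=(\frac N2+1)I\Gamma(z)$. This gives
\begin{equation}\label{field}
\delta^{-N/2}X=F_0'(z)a_0n+\delta\Bigl(bF_1'(z)a_0n+F_0(z)\bigl(\nabla a_0+(\tfrac N2+1)a_1n\bigr)\Bigr)+O(\delta^2),
\end{equation}
with all coefficients evaluated at $p$. Fix $\vartheta\in(0,\frac16)$, small in terms of $\Lambda$, and distinguish three ranges.
\begin{itemize}
\item For $z\geq\frac12-\vartheta$, the right-hand side of \eqref{field} is a non-negative multiple of $n(p)$ plus $\delta(w+O(\vartheta)+o(1))$. For $z\geq\frac12$ it equals $\delta(w+o(1))$.
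\item For $\frac14\leq z\leq\frac12-\vartheta$ the first term dominates, so $X$ is a positive multiple of $n(q)+o(1)$.
\item For $0<z\leq\frac14$ the function $\gamma(p)$ is non-negative and not identically zero. By Lemma \ref{lem:cone}, $X$ is again a positive multiple of $n(q)+o(1)$.
\end{itemize}
Hence $n(p)\cdot X\geq\kappa|X|>0$ with $\kappa$ independent of $\delta$. It follows that $\dot z<0$ along \eqref{model}, and that
\[
\frac{dm}{dz}=\delta\,\frac{X}{n\cdot X}=O(\delta).
\]
So the orbit stays in $|p-q|\leq\sqrt\delta$, has finite length, and $z\to0$. As $\delta\to0$, the bounded quotient $X/(n\cdot X)$ tends to $\Lambda w$ uniformly on $[\frac12,1]$. It tends to $n(q)/|n(q)|^2$ for $z<\frac12$, since $\vartheta$ may be taken arbitrarily small. Integration gives \eqref{path}.
\end{proof}

\subsection{Construction of the solution}
We treat maxima and minima in parallel by writing
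\[
c_\pm(p):=c(\pm p),\qquad n_\pm:=\nabla c_\pm,\qquad\tau_\pm(p):=\pm\tau(\pm p).
\]
Then $K_\ell=\{c_+\leq\ell_+\}\cap\{c_-\leq\ell_-\}$. By (R1) and (R2) there is $\eta_0>0$ such that, for $\ell\in[1-\eta_0,1]^2$, the curve $\del K_\ell$ is a curvilinear polygon depending continuously on $\ell$. Its sides lie alternately in $\{c_+=\ell_+\}$ and $\{c_-=\ell_-\}$, and they meet transversally. We call them $(+)$-sides and $(-)$-sides. Vertices do occur, since $c_+-c_-$ is odd. The map $p\mapsto-p$ preserves orientation. Hence, if $\eta_0$ is small, $\tau_\pm$ is a non-zero anticlockwise tangent field along each closed $(\pm)$-side.

Fix a point $q_0\in\del K_{(1,1)}$ which is not a vertex, and let $p_g(t)$ be the solution of \eqref{ode} with $p_g(0)=q_0$.

\begin{de}
A \emph{state} is a triple $(g,\ell,q)$, with $g$ as in Proposition \ref{prop:cm} and $\ell\in(1-\eta_0,1]^2$, such that
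\begin{enumerate}[(i)]
\item $g=0$ on $[-\ell_-,\ell_+]$, and $yg(y)\geq0$ in a neighbourhood of this interval;
\item $p_g(t)\to q$ as $t\to\infty$, where $q\in\del K_\ell$ is not a vertex.
\end{enumerate}
\end{de}

For example, $(0,(1,1),q_0)$ is a state. A \emph{$(+)$-step} at $q$ is a function $\gamma$ given by Lemma \ref{lem:model}. A \emph{$(-)$-step} at $q$ is a function $y\mapsto-\gamma(-y)$, where $\gamma$ is a $(+)$-step at $-q$. For a step $\gamma$ of sign $\varsigma$, the solution $m$ of \eqref{model} satisfies \eqref{path} with $c_\varsigma,n_\varsigma,\tau_\varsigma$ in place of $c,n,\tau$.

Let $(g,\ell,q)$ be a state, and let $\ell'$ arise from $\ell$ on replacing $\ell_\varsigma$ by $c_\varsigma(q)-\delta$. We call the step \emph{admissible} if $\ell'_\varsigma>1-\eta_0$, the vector $\dot m(0)$ points strictly into $K_\ell$, and $m(t)$ lies in the interior of $K_\ell$ for $0<t\leq\infty$.

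\begin{lemma}\label{lem:step}
Let $\gamma$ be an admissible step for the state $(g,\ell,q)$, and let $\eta'>0$. For all small $\eps>0$ there is $q'$ such that $(g+\eps\gamma,\ell',q')$ is a state,
\[
|q'-m(\infty)|<\eta'\qquad\text{and}\qquad\sup_{t\geq0}|p_{g+\eps\gamma}(t)-p_g(t)|\leq\diam m([0,\infty])+\eta' .
\]
\end{lemma}
\begin{proof}
Condition (i) is clear. Write $p=p_{g+\eps\gamma}$ and $u=p+\sigma_{g+\eps\gamma}(p)$, so that
\[
\dot p=-Pg(u)-\eps P\gamma(u).
\]
Since $\sigma_g=0$ on $K_\ell$, Proposition \ref{prop:cm} gives
\begin{equation}\label{close}
\|u-p\|_\infty\leq C\bigl(\operatorname{dist}(p,K_\ell)+\eps\bigr).
\end{equation}
By symmetry we may assume that $q$ lies on a $(+)$-side. The sign $\varsigma$ of the step is arbitrary. We choose, in this order, a small $\rho_*>0$, a time $t_*$ with $|m(t_*)-m(\infty)|<\rho_*$, a small $\rho>0$, a time $t_0$ with $|p_g(t)-q|<\rho/2$ for $t\geq t_0$, and finally $\eps$. By continuous dependence, $|p-p_g|<\rho/2$ on $[0,t_0]$. After time $t_0$ we follow $p$ through three stages.

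\emph{Entering $K_\ell$.} Let $B$ be a small ball about $q$, independent of $\rho$ and $\eps$. For $p\in B$ the function $u$ is uniformly close to $q$. Hence $g(u)\geq0$, and $g(u)$ vanishes where $u\leq\ell_+$. Lemma \ref{lem:cone} applies to $g(u)$, while $n(q)\cdot P\gamma(q)>0$ by admissibility. Therefore
\[
n(q)\cdot\dot p\leq-\kappa(|\dot p|+\eps)\qquad\text{while }p\in B,
\]
with $\kappa>0$ independent of $\rho$ and $\eps$. So, in finite time and after travelling a distance $O(\rho)$, the point $p$ reaches the compact set
\[
S_\rho:=\{v\in E:|v-q|\leq C\rho,\ n(q)\cdot(v-q)=-\rho|n(q)|\}.
\]
For small $\rho$ this set lies in the interior of $K_\ell$.

\emph{Following $m$.} For small $\rho$, the solutions of $\dot v=-P\gamma(v)$ starting in $S_\rho$ are uniformly close to $m$ on $[0,t_*]$. They stay in a compact subset of the interior of $K_\ell$. Near $q$ this holds because $c_+$ decreases along them, and afterwards it follows from admissibility. On a neighbourhood of that compact set, \eqref{close} gives $g(u)=0$ and
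\[
\dot p=-\eps\bigl(P\gamma(p)+O(\eps)\bigr).
\]
By Gronwall's inequality in the time $\eps t$, the point $p$ follows one of these solutions and arrives within $2\rho_*$ of $m(\infty)$.

\emph{Coming to rest.} In a fixed small ball about $m(\infty)$ we have $g(u)=0$ and $\varsigma\gamma(u)\geq0$, with strict inequality exactly where $\varsigma u>\ell'_\varsigma$. By Lemma \ref{lem:cone},
\[
\frac{d}{dt}c_\varsigma(p)\leq-\kappa'|\dot p|
\]
there, with $\kappa'>0$ independent of $\rho_*$ and $\eps$. All points of $K_{\ell'}$ are rest points, so the non-constant solution $p$ never reaches $K_{\ell'}$. Thus $c_\varsigma(p)>\ell'_\varsigma$ in the ball, and the remaining path has length $O(\rho_*)$. Consequently $p$ stays in the ball and converges to a rest point $q'$.

At $q'$ we have $P\gamma(u)=0$, so $\gamma(u)\equiv0$ by Lemma \ref{lem:cone}. This means that $\varsigma u\leq\ell'_\varsigma$, and $u=q'$ by Proposition \ref{prop:cm}(iii). Hence $c_\varsigma(q')=\ell'_\varsigma$. The other constraint is strict near $m(\infty)$, so $q'$ is not a vertex. Both estimates follow on taking $\rho_*$ and $\rho$ small.
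\end{proof}

\begin{lemma}\label{lem:side}
Let $(g,\ell,q)$ be a state, let $v$ be the next vertex of $\del K_\ell$ anticlockwise from $q$, and let $\eta'>0$. Finitely many applications of Lemma \ref{lem:step} lead to a state $(g',\ell',q')$ such that $|\ell'-\ell|<\eta'$, $|q'-v|<\eta'$, and $q'$ lies on the following side. The orbits $m$ that are used have diameter less than $\eta'$, and their initial points come within $\eta'$ of every point of the arc from $q$ to $v$. In each application $\eps$ may be taken arbitrarily small.
\end{lemma}
\begin{proof}
We may assume that $q$ lies on a $(+)$-side and that $\ell_\pm-\eta'>1-\eta_0$. At $v$, the vector $\tau_-$ points along the following side, which lies in $\{c_+\leq\ell_+\}$. By transversality, $n_+\cdot\tau_-<0$ near $v$. Choose $q''$ strictly between $q$ and $v$, in this neighbourhood, with $|q''-v|$ and $\ell_--c_-(q'')$ much smaller than $\eta'$. The closed arc from $q$ to $q''$ is an orbit segment of $\tau_+$ on which $c_-<\ell_-$.

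Apply $(+)$-steps repeatedly, with fixed $\Lambda$ and $\delta$, and with tolerance $\delta^2$ in Lemma \ref{lem:step}. Near the arc these steps are admissible when $\delta$ is small. By \eqref{path}, the successive limit points satisfy
\[
q_{j+1}=q_j+\frac{\delta\Lambda}{2}\Bigl(\tau_+-\frac{2n_+}{\Lambda|n_+|^2}\Bigr)(q_j)+o(\delta).
\]
This is an Euler scheme for a vector field which tends to $\tau_+$ as $\Lambda\to\infty$. Taking first $\Lambda$ large and then $\delta$ small, we follow the arc as closely as we wish and arrive near $q''$. Since the current value of $\ell_+$ is $c_+(q_j)$, its total decrease is arbitrarily small.

Now make one $(-)$-step, with a new large $\Lambda$ and a new small $\delta$. We have $n_+\cdot\tau_-<0$. By \eqref{path}, $c_+(m)$ has strictly negative time derivative while $z\geq\frac12$, and it decreases by an amount of order $\Lambda\delta$. Afterwards it changes by at most $C\delta$, with $C$ independent of $\Lambda$. Meanwhile $c_-(m)$ decreases throughout. So this step is admissible, and it ends on the following $(-)$-side.
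\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ratchet}]
Start from $(0,(1,1),q_0)$ and apply Lemma \ref{lem:side} infinitely often, with tolerances whose sum is less than $\eta_0$. Enumerate all intermediate states as $(g_j,\ell^j,q_j)$, where $g_{j+1}=g_j+\eps_j\gamma_j$. Then $\ell^j$ decreases to a limit $\ell$, and the diameters $d_j$ of the orbits $m$ tend to $0$. The sides are traversed cyclically, so the set of accumulation points of $(q_j)$ is exactly $\del K_\ell$.

Once $g_j$ is known, choose $t_j\geq t_{j-1}+1$ such that $|p_{g_j}(t)-q_j|\leq2^{-j}$ for $t\geq t_j$. Then take $\eps_j$ so small that
\begin{gather*}
\eps_j\|\gamma_j\|_s<2^{-j-2}\min\{\eta,\eps_0\},\\
\sup_{[0,t_j]}|p_{g_{j+1}}-p_{g_j}|\leq2^{-j},\qquad\sup_{[0,\infty)}|p_{g_{j+1}}-p_{g_j}|\leq d_j+2^{-j}.
\end{gather*}
The sum $g=\sum_j\eps_j\gamma_j$ has compact support, vanishes on $[-\ell_-,\ell_+]$ and satisfies $\|g\|_s<\min\{\eta,\eps_0\}$. By Proposition \ref{prop:cm}(i), $p_{g_j}\to p_g$ locally uniformly. For $t\in[t_j,t_{j+1}]$ we obtain
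\[
|p_g(t)-q_j|\leq|p_g-p_{g_{j+1}}|(t)+|p_{g_{j+1}}-p_{g_j}|(t)+|p_{g_j}(t)-q_j|\leq d_j+3\cdot2^{-j}.
\]
Thus $p_g$ is bounded and its $\omega$-limit set is $\del K_\ell$. Since $\sigma_g$ is continuous and vanishes on $K_\ell$, the same holds for $u=p_g+\sigma_g(p_g)$.
\end{proof}

\section{Norm-Resolvent Convergence}\label{sec:norm}
For an open set $U\subset\Om$ and a bounded potential $\mu\geq0$, let $R(U,\mu)$ be the inverse of $-\Delta+\mu$ with Dirichlet conditions on $\del U$. We regard it as an operator on $L^2(\Om)$, by restriction and extension by zero. The following version of the strange term is essentially known. Its proof uses the test functions of \cite{CM} and, as in \cite{Ros}, weakly convergent right-hand sides.

\begin{prop}\label{prop:hom}
The following limits hold in operator norm, uniformly for $\mu\geq0$ in a compact subset of $L^\infty(\Om)$:
\begin{enumerate}[(i)]
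\item $R(\Om_\eps(\mu),0)\to R(\Om,\mu)$ as $\eps\to0$;
\item $R(\Om,\mu+M\mathbf 1_{\Om\setminus U})\to R(U,\mu)$ as $M\to\infty$, if $U\Subset\Om$ is Lipschitz.
\end{enumerate}
\end{prop}
\begin{proof}
The limit operators are compact and depend continuously on $\mu$. It is therefore enough to prove strong $L^2$ convergence of the solutions when the potentials converge uniformly and the right-hand sides converge weakly.

For (i), let $\mu_\eps\to\mu$, $F_\eps\rightharpoonup F$ and $u_\eps=R(\Om_\eps(\mu_\eps),0)F_\eps$. A subsequence of $u_\eps$ converges to some $u$, weakly in $H_0^1(\Om)$ and strongly in $L^2$. Let $w_\eps$ be the continuous function which is $0$ on the holes, $1$ outside the balls $B_\eps(i)$, $i\in L_\eps$, and harmonic in between. By \eqref{radii}, $\|\nabla w_\eps\|_2^2\leq\int\mu_\eps$, and Poincar\'e's inequality gives $\|1-w_\eps\|_2=O(\eps)$. Hence $w_\eps\rightharpoonup1$ in $H^1(\Om)$.

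Let $\phi\in C_c^\infty(\Om)$, and let $\langle\cdot\rangle_i$ denote the mean over $\del B_\eps(i)$. For small $\eps$, integration by parts and \eqref{radii} give
\[
\int\nabla w_\eps\cdot\nabla(u_\eps\phi)=\sum_{i\in L_\eps}\langle u_\eps\phi\rangle_i\int_{Q_i}\mu_\eps=\int\mu_\eps u_\eps\phi+O(\eps).
\]
Here we used the scaled Poincar\'e inequality $\|v-\langle v\rangle_i\|_{L^2(Q_i)}\leq C\eps\|\nabla v\|_{L^2(Q_i)}$. Testing the equation for $u_\eps$ with $w_\eps\phi$ yields
\[
\int F_\eps w_\eps\phi=\int w_\eps\nabla u_\eps\cdot\nabla\phi+\int\nabla w_\eps\cdot\nabla(u_\eps\phi)-\int u_\eps\nabla w_\eps\cdot\nabla\phi .
\]
In the limit, $\int F\phi=\int\nabla u\cdot\nabla\phi+\int\mu u\phi$, which proves (i).

In (ii) the solutions are bounded in $H^1_0(\Om)$, and their $L^2$ norms on $\Om\setminus U$ are $O(M^{-1/2})$. Since $U$ is Lipschitz, every weak limit lies in $H^1_0(U)$. Testing with $C_c^\infty(U)$ identifies it.
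\end{proof}

\section{Perforated Domains}\label{sec:perforated}
\subsection{A potential with a ratchet}
The example is separable in elliptic coordinates.

\begin{prop}\label{prop:potential}
There exist a Lipschitz domain $U$, a potential $0\leq\mu\in L^\infty(U)$ and a Dirichlet eigenvalue $\lambda$ of $-\Delta+\mu$ whose eigenspace $E$ is a ratchet. Moreover, $\mu$ vanishes on an open set $O$ containing $x_p$ for all $p\in\mathcal C$. If $\phi_1,\phi_2$ is a basis of $E$, then $\phi_1^2,\phi_1\phi_2,\phi_2^2$ are linearly independent on $\{\mu>0\}$.
\end{prop}
\begin{proof}
\emph{Step 1: a Hill equation.} On $\R/2\pi\mathbb Z$ take the points $\xi_1=\frac\pi8$, $\xi_2=\frac{3\pi}8$, $\xi_3=\frac{5\pi}4$, with indices modulo $3$. The gap from $\xi_j$ to $\xi_{j+1}$ is denoted by $l_j$, so $l_1=\frac\pi4$ and $l_2=l_3=\frac{7\pi}8$. We shall use that
\begin{equation}\label{points}
\sin2\xi_j>0\quad\text{and}\quad l_j<\pi\qquad(j=1,2,3).
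\end{equation}
Choose pairwise independent vectors $v_j\in\R^2$ with $l_2v_1+l_3v_2+l_1v_3=0$. Let $\Theta_0$ be the periodic, piecewise linear curve with $\Theta_0(\xi_j)=v_j$. Its derivative jumps at $\xi_j$ by $-\kappa_j^0v_j$, where $\kappa_j^0=2\pi/(l_{j-1}l_j)$. Hence all solutions of $\theta''+\sum_j\kappa_j^0\delta_{\xi_j}\theta=0$ are periodic.

For large $k$ and $\kappa$ near $\kappa^0$, put
\[
J_j:=\Bigl(\xi_j,\ \xi_j+\frac{\kappa_j}{k^2\sin^2\xi_j}\Bigr),\qquad J:=J_1\cup J_2\cup J_3,\qquad W(\xi):=k^2\sin^2\xi\;\mathbf 1_J(\xi).
\]
Rescaling each $J_j$ to unit length shows that the monodromy of $\theta''+W\theta=0$ is a smooth $SL_2(\R)$-valued function of $(\kappa,k^{-2})$ up to $k^{-2}=0$. At $(\kappa^0,0)$ it is the identity. Its derivative in $\kappa_j$ there is a non-zero nilpotent map, whose kernel consists of the solutions vanishing at $\xi_j$. These three kernels are distinct, so the three derivatives form a basis of $\mathfrak{sl}_2(\R)$.

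By the implicit function theorem, for large $k$ we can choose $\kappa$ so that all solutions of $\theta''+W\theta=0$ are periodic. They are the functions $\alpha\cdot\Theta$, $\alpha\in\R^2$, where $\Theta\to\Theta_0$ uniformly as $k\to\infty$.

Let $\alpha\neq0$ satisfy $\max\alpha\cdot\Theta_0\geq\max(-\alpha\cdot\Theta_0)$. Then the maximum is attained at only one $\xi_j$. Indeed, if for instance $\alpha\cdot v_1=\alpha\cdot v_2=1$, then $\alpha\cdot v_3=-(2\pi-l_1)/l_1<-1$ by \eqref{points}. So $\alpha\cdot\Theta_0$ has positive slope before that $\xi_j$ and negative slope after it.

The function $\alpha\cdot\Theta$ is linear between the intervals $J_j$, and strictly concave on those on which it is positive. By compactness we can therefore fix $k$ so large that the following holds. Whenever $\alpha\neq0$ and $\max\alpha\cdot\Theta\geq\max(-\alpha\cdot\Theta)$, the maximum is attained at a single point $\xi_\alpha$, and $\xi_\alpha\in J$. We also arrange that $\sin2\xi>0$ on $J$, and that values of $\Theta$ on different intervals $J_j$ are linearly independent. Finally, if the two maxima are equal, then $\xi_\alpha$ and $\xi_{-\alpha}$ lie in different intervals, since $\Theta$ is almost constant on each.

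\emph{Step 2: the potential.} Let $Y$ be a solution of $Y''+k^2\sinh^2y\,Y=0$ which is positive between consecutive zeros $y_1<y_2$, with maximum $Y(y_0)=1$. It is the Dirichlet ground state of $-\del_y^2-k^2\sinh^2y$ on $(y_1,y_2)$, with eigenvalue $\nu_1=0$. As $y_1\to\infty$, Sturm comparison gives $y_2-y_1\to0$ and $k^2\sinh^2y=(1+o(1))\pi^2(y_2-y_1)^{-2}$ on this interval. Hence the second eigenvalue $\nu_2$ tends to infinity. Fix the interval so that $\sinh y_1>1$ and $\nu_2>k^2$.

Write $x_1+ix_2=\cosh(y+i\xi)$. The planar metric becomes $(\sin^2\xi+\sinh^2y)(d\xi^2+dy^2)$. Define
\begin{gather*}
U:=\Bigl\{y_1<y<y_2,\ |x_j|<\frac{\pi}{2k}\text{ for }3\leq j\leq N\Bigr\},\qquad O:=U\cap\{\xi\in J\},\\
\mu:=\frac{k^2\sin^2\xi-W(\xi)}{\sin^2\xi+\sinh^2y},\qquad\lambda:=(N-1)k^2 .
\end{gather*}
Then $\mu\geq0$, and $\mu=0$ on $O$. We claim that the eigenspace of $\lambda$ consists exactly of the functions
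\[
p_\alpha=(\alpha\cdot\Theta(\xi))\,Y(y)\prod_{j=3}^N\cos kx_j,\qquad\alpha\in\R^2 .
\]
Higher modes in $x_3,\dots,x_N$ cannot occur, since they add at least $3k^2$ to the energy and the planar operator is positive. For the lowest mode the equation reads
\[
v_{\xi\xi}+Wv+v_{yy}+k^2\sinh^2y\;v=0 .
\]
Expanding in the eigenfunctions in $y$, we obtain $\theta_j''+(W-\nu_j)\theta_j=0$. For $j\geq2$ we have $W-\nu_j<0$, so the only periodic solution is zero. This proves the claim.

\emph{Step 3: the ratchet conditions.} Let $p_\alpha\in\mathcal C$. Its only maximum point is given by $\xi=\xi_\alpha$, $y=y_0$, $x_3=\dots=x_N=0$, and lies in $O$. The Hessian is diagonal in these coordinates, and
\[
c=\alpha\cdot\Theta(\xi_\alpha),\qquad h=(k^2c)^NH(\xi_\alpha),\qquad H(\xi):=\frac{\sin^2\xi\,\sinh^2y_0}{(\sin^2\xi+\sinh^2y_0)^2}.
\]
This gives (R1). Since $dc=\Theta(\xi_\alpha)\cdot d\alpha$, Step 1 gives (R2). Differentiating $\alpha\cdot\Theta'(\xi_\alpha)=0$, we find $d\xi_\alpha=(Wc)^{-1}\Theta'\cdot d\alpha$. Therefore
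\[
dc\wedge dh=(k^2c)^N\,\frac{H'(\xi_\alpha)}{W(\xi_\alpha)\,c}\,\det(\Theta,\Theta')\,d\alpha_1\wedge d\alpha_2 .
\]
The Wronskian $\det(\Theta,\Theta')$ is a non-zero constant. Also $H'>0$ on $J$, because $\sin2\xi>0$ there and $\sinh y_0>1$. This proves (R3).

Finally, the direction of $\Theta$ is not constant on any interval, so no non-zero quadratic form vanishes along an arc of $\Theta$. This gives the last assertion.
\end{proof}

\subsection{Proof of Theorem \ref{th:dirichlet}}
After a dilation and a translation we may assume $U\Subset\Om$. Extend $\mu$ and the elements of $E$ by zero to $\overline\Om$, and let $\phi_1,\phi_2$ be an orthonormal basis of $E$. Perforation will in general split the double eigenvalue, so we introduce two parameters. Put $\chi_1=\phi_1^2-\phi_2^2$, $\chi_2=2\phi_1\phi_2$ and
\[
\mu_\beta:=\mu\,(1+\beta_1\chi_1+\beta_2\chi_2),
\]
where $\beta$ ranges over a closed disc about $0$, so small that the bracket is positive. By Proposition \ref{prop:hom} there are $M_j\to\infty$ and $\eps_j\to0$ such that the domains
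\[
D_j(\beta):=\Om_{\eps_j}(\mu_\beta+M_j\mathbf 1_{\Om\setminus U})
\]
satisfy $R(D_j(\beta),0)\to R(U,\mu_\beta)$ in norm, uniformly in $\beta$. We can also ensure that the total volume and surface area of the holes tend to $0$. For fixed $j$, the centres of the holes do not depend on $\beta$ and the radii depend continuously on it. Hence $R(D_j(\beta),0)$ is norm continuous in $\beta$.

If the disc is small and $j$ is large, both $-\Delta+\mu_\beta$ on $U$ and $-\Delta$ on $D_j(\beta)$ have exactly two eigenvalues near $\lambda$. Project $\phi_1,\phi_2$ onto the corresponding spectral subspaces and orthonormalise. In these bases the two operators are represented by symmetric $2\times2$ matrices $A(\beta)$ and $A_j(\beta)$. They are continuous in $\beta$, and $A_j\to A$ uniformly. First order perturbation theory gives
\[
(A_{11}-A_{22},\,2A_{12})(\beta)=\mathsf G\beta+O(|\beta|^2),\qquad\mathsf G_{ab}=\int\mu\chi_a\chi_b .
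\]
The Gram matrix $\mathsf G$ is invertible by Proposition \ref{prop:potential}. By stability of the Brouwer degree, there are $\beta^j\to0$ for which $A_j(\beta^j)$ is a multiple of the identity. Thus $D_j:=D_j(\beta^j)$ has an eigenvalue $\lambda_j\to\lambda$ of multiplicity exactly two. Our bases define isomorphisms $\iota_j$ from $E$ onto its eigenspace $E_j$, with $\iota_jp\to p$ in $L^2(\Om)$.

We now check the hypotheses of Lemma \ref{lem:open}, with $Z=\overline\Om$. A compact subset of $O$ meets no hole when $j$ is large, so (a) follows from interior regularity. For (b), let $v_j$ be the positive part of $\iota_jp$, extended by zero. The functions $v_j$ are uniformly bounded, because the Dirichlet heat kernel is dominated by the free one. They satisfy $-\Delta v_j\leq\lambda_jv_j\leq C$ in $\R^N$. Hence
\[
v_j(x_j)\leq\frac1{|B_r|}\int_{B_r(x_j)}v_j+Cr^2\qquad\text{for all }r>0 .
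\]
Letting $j\to\infty$ and then $r\to0$ gives (b), since $p$ is continuous.

So $E_j$ is a ratchet for large $j$, and Theorem \ref{th:ratchet} completes the proof.\qed

\section{Graph-like Domains}\label{sec:graph}
In this section we prove Theorem \ref{th:neumann}. The underlying graph is a triangle. Its vertex neighbourhoods have fixed size and its edge neighbourhoods have radius $\eps$. In the limit $\eps\to0$ the vertices decouple and $dc\wedge dh$ vanishes, so (R3) will come from the first correction term.

\subsection{The vertex neighbourhood}
\begin{lemma}\label{lem:vertex}
There is a smooth convex domain $V$ with a simple Neumann eigenvalue $\lambda=k^2>0$, an eigenfunction $\varphi$ and a point $x_0\in V$ such that
\begin{enumerate}[(i)]
\item $\varphi(x_0)=1$, $|\varphi|<1$ on $\overline V\setminus\{x_0\}$, and $-0.41<\varphi<0$ on $\del V$;
\item $\nabla^2\varphi(x_0)$ is negative definite and is not a multiple of the identity.
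\end{enumerate}
\end{lemma}
\begin{proof}
Start with the first non-constant radial eigenfunction of the unit ball, normalised by $\varphi(0)=1$. Here $k$ is the first positive zero of $J_{N/2}$. The eigenvalue is simple. Otherwise $lJ_{N/2+l-1}(k)=kJ_{N/2+l}(k)$ for some $l\geq1$, and the recurrence relations would make $k$ algebraic. But the non-zero zeros of Bessel functions of rational order are transcendental, by Siegel's theorem \cite[\S15.28]{Wat}.

The function $\varphi$ is radially decreasing and has mean zero. As a spherical mean of plane waves, it is an average of values of $J_0$, so $\varphi\geq\min J_0>-0.41$. Thus (i) holds, and the maximum is non-degenerate.

Now deform the boundary to $r=1+tY_2$, where $Y_2\neq0$ is a spherical harmonic of degree two. At $t=0$ the derivative of the eigenvalue vanishes. The derivative $\dot\varphi$ of the eigenfunction solves $(\Delta+\lambda)\dot\varphi=0$ with $\del_r\dot\varphi=\lambda\varphi(1)Y_2$ on the sphere. So $\nabla^2\dot\varphi(0)$ has a non-zero trace-free part. The maximum stays at $0$ by symmetry, and any small $t\neq0$ will do.
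\end{proof}

For $v$ close to $\varphi$ in $C^4$ near $x_0$, let $x_v$ be the nearby maximum point and put
\[
\mathcal H(v):=\log\det\bigl(-\nabla^2v(x_v)\bigr)-N\log v(x_v).
\]
The derivative of $\mathcal H$ at $\varphi$ is a distribution $\mathcal D$ supported at $x_0$. Since $\mathcal H$ is homogeneous of degree zero, $\mathcal D(\varphi)=0$. If $v(x_0)=0$ and $\nabla v(x_0)=0$, then
\[
\mathcal D(v)=\operatorname{tr}\bigl(\nabla^2\varphi(x_0)^{-1}\nabla^2v(x_0)\bigr).
\]
Every trace-free symmetric matrix is the Hessian of such a solution of $(\Delta+\lambda)v=0$. So, by (ii), $\mathcal D$ does not annihilate all local solutions of this equation.

Because $\mathcal D(\varphi)=0$, there is a distribution $w$, smooth on $\overline V\setminus\{x_0\}$, with $(-\Delta-\lambda)w=\mathcal D$ and $\del_\nu w=0$. The quotient $w/\varphi$ is not constant on $\del V$. Otherwise some $w-C\varphi$ would have zero Cauchy data and hence be supported at $x_0$. Then $\mathcal D=(-\Delta-\lambda)(w-C\varphi)$ would annihilate all local solutions. We may therefore fix $z_\pm\in\del V$ with
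\begin{equation}\label{chiral}
\varphi(z_-)w(z_+)-\varphi(z_+)w(z_-)\neq0 .
\end{equation}

\subsection{Attaching the edges}
Let $\mathsf R$ be the rotation by $2\pi/3$ in the $(x_1,x_2)$-plane. Translate $V$ so that its three images under powers of $\mathsf R$ are far apart. Join $z_+$ to $\mathsf Rz_-$ by a smooth simple curve which runs outside these three bodies, meets them orthogonally, and is disjoint from its own rotated images. We choose its length $L$ with $kL\in\frac\pi2+2\pi\mathbb Z$, and denote arc length by $\xi$. Prolong the three curves slightly into the bodies. Let $D_\eps$ be the union of the bodies and the $\eps$-neighbourhoods of the curves. It is an $\mathsf R$-invariant Lipschitz domain. Let $A_\eps$ be the volume of the $(N-1)$-dimensional ball of radius $\eps$.

We use the following classical fact (\cite{Arr}; cf. also \cite{Jim,EP}). As $\eps\to0$, the Neumann eigenvalues of $D_\eps$ converge, with multiplicity, to the union of the Neumann spectra of the bodies and the Dirichlet spectra of $-d^2/d\xi^2$ on the edges. Since $\sin kL\neq0$, exactly three eigenvalues tend to $\lambda$, and the others stay away from it.

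Let $Z$ be the union of the closed bodies and the curves. For $\zeta^3=1$ define a continuous function $\Psi^\zeta:Z\to\mathbb C$ by $\Psi^\zeta\circ\mathsf R=\zeta\Psi^\zeta$ and
\[
\Psi^\zeta=\varphi\ \text{ on }\overline V,\qquad\Psi^\zeta(\xi)=\varphi(z_+)\cos k\xi+\zeta\varphi(z_-)\sin k\xi\ \text{ on the first edge}.
\]
Estimates of the following kind go back to \cite{Jim}.

\begin{lemma}\label{lem:tube}
For each $\zeta$ there is a Neumann eigenfunction $\Psi_\eps$ of $D_\eps$, with $\Psi_\eps\circ\mathsf R=\zeta\Psi_\eps$ and eigenvalue $\lambda_\eps\to\lambda$, such that $\Psi_\eps(x_\eps)\to\Psi^\zeta(x)$ whenever $\overline{D_\eps}\ni x_\eps\to x$. Moreover, uniformly in $v\in C^\infty(\overline V)$ with $\del_\nu v=0$,
\begin{equation}\label{flux}
\frac1{A_\eps}\int_V\Psi_\eps(-\Delta-\lambda_\eps)v=k\zeta\varphi(z_-)v(z_+)+k\bar\zeta\varphi(z_+)v(z_-)+o(1)\|v\|_{C^1}.
\end{equation}
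\end{lemma}
\begin{proof}
Extend $\Psi^\zeta$ to $D_\eps$ so that it is constant on the cross-sections of the tubes, interpolating in the pieces of length $\eps$ at their ends. This gives uniformly Lipschitz functions $\Phi_\eps$ with the same symmetry. For $\phi\in H^1(D_\eps)$ of norm one, consider
\[
\int_{D_\eps}\nabla\Phi_\eps\cdot\nabla\phi-\lambda\Phi_\eps\phi .
\]
The bodies contribute zero. The end pieces and the curvature of the tubes contribute $O(\eps^{N/2})$. After integration by parts in $\xi$, there remain only integrals of $\phi$, with bounded weights, over cross-sections near the ends. Up to $O(\eps^{N/2})$, these are bounded by integrals of $|\phi|$ over the mouths of the tubes. The latter are $o(A_\eps^{1/2})$, by H\"older's inequality and the trace embedding $H^1(V)\subset L^r(\del V)$ for some $r>2$.

Let $\Psi_\eps$ be the projection of $\Phi_\eps$ onto the spectral subspace of the three eigenvalues near $\lambda$. By the above and the spectral gap,
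\begin{equation}\label{quasi}
\|\Psi_\eps-\Phi_\eps\|_{H^1(D_\eps)}=o(A_\eps^{1/2}).
\end{equation}
In particular each of the three symmetry classes contains exactly one of these eigenvalues, so $\Psi_\eps$ is an eigenfunction.

The one-dimensional Sobolev inequality along lines gives
\[
\int_{D_\eps\cap B_\eps(x)}|\phi|^2\leq C\eps\|\phi\|^2_{H^1(D_\eps)}
\]
for all $\phi$, uniformly in $x\in\overline{D_\eps}$. By \eqref{quasi}, the mean of $|\Psi_\eps-\Phi_\eps(x)|^2$ over $D_\eps\cap B_\eps(x)$ therefore tends to zero uniformly. The domains $\eps^{-1}D_\eps$ are uniformly Lipschitz. The local boundedness estimate for the Neumann problem, applied to $\Psi_\eps$ minus the constant $\Phi_\eps(x)$, now gives $\|\Psi_\eps-\Phi_\eps\|_\infty\to0$.

To prove \eqref{flux}, extend $v$ into the two adjacent tubes in the same manner, as a function of $\xi$ which vanishes beyond their midpoints. Use this extension as a test function for $\Psi_\eps$. By \eqref{quasi}, replacing $\Psi_\eps$ by $\Phi_\eps$ in the tubes costs $o(A_\eps)\|v\|_{C^1}$. Integration by parts in $\xi$ then leaves $A_\eps v(z_\pm)$ times the derivatives of $\Psi^\zeta$ along the edges, directed away from $V$. These are $k\zeta\varphi(z_-)$ at $z_+$ and $k\bar\zeta\varphi(z_+)$ at $z_-$.
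\end{proof}

\subsection{Proof of Theorem \ref{th:neumann}}
Taking $v=\varphi$ in \eqref{flux}, we find
\[
(\lambda-\lambda_\eps)\|\varphi\|_{L^2(V)}^2=A_\eps\bigl(2k\varphi(z_+)\varphi(z_-)\Re\zeta+o(1)\bigr).
\]
The eigenvalues for $\zeta=e^{\pm2\pi i/3}$ coincide by complex conjugation, and by this formula they differ from the one for $\zeta=1$. Fix $\zeta=e^{2\pi i/3}$. Then $\lambda_\eps$ is exactly double, with eigenspace
\[
E_\eps=\{\Re(\bar\alpha\Psi_\eps):\alpha\in\mathbb C\}.
\]

Consider first the limit space $\{\Re(\bar\alpha\Psi^\zeta)\}\subset C(Z)$. For $\alpha=e^{i\theta}$ the values at the points $\mathsf R^jx_0$ are $\cos(\theta-2\pi j/3)$, and the largest of their moduli is at least $\sqrt3/2$. On the edges, $|\Psi^\zeta|<0.82<\sqrt3/2$. By Lemma \ref{lem:vertex}, the cone $\mathcal C$ therefore consists of the three sectors $|\theta-2\pi j/3|\leq\pi/6$. In the $j$-th sector the only maximum point is $\mathsf R^jx_0$, and it is non-degenerate. So (R1) holds, and (R2) holds because different powers of $\zeta$ are independent over $\R$. By Lemma \ref{lem:open}, $E_\eps$ satisfies (R1) and (R2) for small $\eps$, and its cone lies in the sectors $|\theta-2\pi j/3|\leq\pi/5$.

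It remains to verify (R3). Multiplying $\Psi_\eps$ by a phase which tends to $1$, we may assume that $\int_V\Psi_\eps\varphi$ is real. Then $\psi_\eps:=A_\eps^{-1}\Im\Psi_\eps$ is orthogonal to $\varphi$ on $V$. Given $\chi\in C_c^\infty(V)$, let $\chi^\perp$ be its component orthogonal to $\varphi$. Let $v_\eps\perp\varphi$ solve the Neumann problem $(-\Delta-\lambda_\eps)v_\eps=\chi^\perp$. Then $v_\eps$ converges in $C^1(\overline V)$ to the corresponding solution $v$ for $\lambda$. The imaginary part of \eqref{flux} gives
\[
\int_V\psi_\eps\chi\to k\Im\zeta\,\bigl(\varphi(z_-)v(z_+)-\varphi(z_+)v(z_-)\bigr).
\]
So $\psi_\eps$ converges in distributions to some $\psi$. Since $(\Delta+\lambda_\eps)\psi_\eps=0$, it converges in $C^\infty_{\rm loc}(V)$. Letting $\chi$ run through mollifications of $\mathcal D$, we obtain from \eqref{chiral} that $\mathcal D(\psi)\neq0$.

For $\alpha=e^{i\theta}$ with $|\theta|\leq\pi/5$, the maximum of $\Re(\bar\alpha\Psi_\eps)$ lies near $x_0$, and
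\[
\frac{d}{d\theta}\log\frac{h}{c^N}=\frac{d}{d\theta}\mathcal H\bigl(\Re\Psi_\eps+A_\eps\tan\theta\;\psi_\eps\bigr)=\frac{A_\eps}{\cos^2\theta}\bigl(\mathcal D(\psi)+o(1)\bigr).
\]
Since $c$ increases radially and $h/c^N$ is homogeneous of degree zero, $dc\wedge dh$ has the sign of $\mathcal D(\psi)$ in this sector. The symmetry $\mathsf R$ acts on $E_\eps$ as a rotation, so the sign is the same in the other two sectors. Hence $E_\eps$ is a ratchet for small $\eps$.

Fix such an $\eps$ and round off the six junctions symmetrically. This gives smooth $\mathsf R$-invariant domains which converge to $D_\eps$ with uniform Lipschitz constants. Their Neumann eigenvalues and eigenspaces converge, and their eigenfunctions are uniformly H\"older continuous. The eigenvalue stays double by symmetry, and its eigenspace stays a ratchet by Lemma \ref{lem:open}. Theorem \ref{th:ratchet} now provides a non-convergent bounded solution. Adding a constant to it, and translating $f$ accordingly, makes it positive.\qed

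\section{Conclusion}
Bounded solutions of $u_t=\Delta u+f(u)$ on smooth bounded domains need not converge, in any dimension $N\geq2$ and for either boundary condition. In particular, even for spatially homogeneous equations, analyticity in Simon's theorem cannot be weakened to Gevrey regularity of any order $s>1$.

Unlike the $x$-dependent examples of \cite{PS}, our construction needs a double eigenvalue and so requires a choice of domain. Two questions therefore remain open. The first is whether non-convergence occurs on a convex domain; by Theorem \ref{th:ratchet} it would suffice to find a ratchet there. The second is whether it occurs for positive solutions of the Dirichlet problem, since the solutions in Theorem \ref{th:dirichlet} change sign.

\begin{thebibliography}{PdM82}
\bibitem[Arr95]{Arr} {\sc J. M. Arrieta}, {\em Neumann eigenvalue problems on exterior perturbations of the domain}, J. Differential Equations, 118 (1995), pp.~54--103.
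\bibitem[CDR18]{CDR} {\sc K. Cherednichenko, P. Dondl and F. R\"osler}, {\em Norm-resolvent convergence in perforated domains}, Asymptot. Anal., 110 (2018), pp.~163--184.
\bibitem[CM97]{CM} {\sc D. Cioranescu and F. Murat}, {\em A strange term coming from nowhere}, Progr. Nonlinear Differential Equations Appl., 31 (1997), pp.~45--93.
\bibitem[CdV88]{CdV} {\sc Y. Colin de Verdi\`ere}, {\em Sur une hypoth\`ese de transversalit\'e d'Arnold}, Comment. Math. Helv., 63 (1988), pp.~184--193.
\bibitem[DP99]{DP} {\sc E. N. Dancer and P. Pol\'a\v cik}, {\em Realization of vector fields and dynamics of spatially homogeneous parabolic equations}, Mem. Amer. Math. Soc., 140 (1999), no.~668.
\bibitem[EP05]{EP} {\sc P. Exner and O. Post}, {\em Convergence of spectra of graph-like thin manifolds}, J. Geom. Phys., 54 (2005), pp.~77--115.
\bibitem[HR92]{HR} {\sc J. K. Hale and G. Raugel}, {\em Convergence in gradient-like systems with applications to PDE}, Z. Angew. Math. Phys., 43 (1992), pp.~63--124.
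\bibitem[HJ15]{HJ} {\sc A. Haraux and M. A. Jendoubi}, {\em The Convergence Problem for Dissipative Autonomous Systems}, Springer, 2015.
\bibitem[HP92]{HP} {\sc A. Haraux and P. Pol\'a\v cik}, {\em Convergence to a positive equilibrium for some nonlinear evolution equations in a ball}, Acta Math. Univ. Comenian., 61 (1992), pp.~129--141.
\bibitem[Hen81]{Hen} {\sc D. Henry}, {\em Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. 840, Springer, 1981.
\bibitem[Jim89]{Jim} {\sc S. Jimbo}, {\em The singularly perturbed domain and the characterization for the eigenfunctions with Neumann boundary condition}, J. Differential Equations, 77 (1989), pp.~322--350.
\bibitem[KP18]{KP} {\sc A. Khrabustovskyi and O. Post}, {\em Operator estimates for the crushed ice problem}, Asymptot. Anal., 110 (2018), pp.~137--161.
\bibitem[MK64]{MK} {\sc V. A. Marchenko and E. Ya. Khruslov}, {\em Boundary-value problems with fine-grained boundary}, Mat. Sb., 65 (1964), pp.~458--472.
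\bibitem[Mat78]{Mat} {\sc H. Matano}, {\em Convergence of solutions of one-dimensional semilinear parabolic equations}, J. Math. Kyoto Univ., 18 (1978), pp.~221--227.
\bibitem[PdM82]{PdM} {\sc J. Palis and W. de Melo}, {\em Geometric Theory of Dynamical Systems}, Springer, 1982.
\bibitem[Pol02]{Pol02} {\sc P. Pol\'a\v cik}, {\em Parabolic equations: asymptotic behavior and dynamics on invariant manifolds}, in Handbook of Dynamical Systems, Vol.~2, North-Holland, 2002, pp.~835--883.
\bibitem[PR96]{PR96} {\sc P. Pol\'a\v cik and K. P. Rybakowski}, {\em Nonconvergent bounded trajectories in semilinear heat equations}, J. Differential Equations, 124 (1996), pp.~472--494.
\bibitem[PS02]{PS} {\sc P. Pol\'a\v cik and F. Simondon}, {\em Nonconvergent bounded solutions of semilinear heat equations on arbitrary domains}, J. Differential Equations, 186 (2002), pp.~586--610.
\bibitem[PY03]{PY} {\sc P. Pol\'a\v cik and E. Yanagida}, {\em On bounded and unbounded global solutions of a supercritical semilinear heat equation}, Math. Ann., 327 (2003), pp.~745--771.
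\bibitem[PR98]{PR98} {\sc M. Prizzi and K. P. Rybakowski}, {\em Inverse problems and chaotic dynamics of parabolic equations on arbitrary spatial domains}, J. Differential Equations, 142 (1998), pp.~17--53.
\bibitem[R\"os18]{Ros} {\sc F. R\"osler}, {\em A strange vertex condition coming from nowhere}, arXiv preprint, 2018.
\bibitem[Sim83]{Sim} {\sc L. Simon}, {\em Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math., 118 (1983), pp.~525--571.
\bibitem[Wat44]{Wat} {\sc G. N. Watson}, {\em A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge University Press, 1944.
\bibitem[Zel68]{Zel} {\sc T. I. Zelenyak}, {\em Stabilization of solutions of boundary value problems for a second order parabolic equation with one space variable}, Differential Equations, 4 (1968), pp.~17--22.
\end{thebibliography}
\end{document}
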